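\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\calclayout
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textnormal{(\roman*)}}

\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\HH}{\mathcal H}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbf B}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname*{osc}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\d}{\,\mathrm d}

\begin{document}

\title[The obstacle problem for nonlocal H\"ormander operators]
{Free boundary regularity in the obstacle problem\\
for nonlocal H\"ormander operators}
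\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the obstacle problem for
\[
 \K=\partial_t+\B(t,x,v)\cdot\nabla_{x,v}+(-\Delta_v)^s,
 \qquad \tfrac12\le s<1,
\]
where $\B$ is any smooth drift satisfying H\"ormander's condition. The
fractional Kolmogorov operator is the model case. At each free-boundary
point, either the solution separates from the obstacle at the rate
$O(r^{2-\eps})$ for every $\eps>0$, or the free boundary is locally a
Euclidean $C^{1,\beta}$ hypersurface in all variables. No thickness or
monotonicity is assumed. In the second case we determine the growth of
the solution, and we show that smooth fit fails precisely at the
characteristic points of the hypersurface. For $s>1/2$ such points occur
even for smooth time-independent obstacles. As a result, the optimal
regularity in $v$ is $C^{2s}$, and the $C^{1+s}$ estimate known for the
fractional heat operator is false for the fractional Kolmogorov operator.

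The proof is based on an oscillation estimate for quotients of
derivatives which is uniform as the free boundary becomes characteristic.
The derivatives satisfy equations with commutator sources and may jump
across the free boundary. We handle both difficulties with a barrier
built from a truncation of the solution.
\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Fix $s\in[1/2,1)$ and write $z=(t,x,v)\in\R\times\R^d\times\R^n$. This
paper concerns the operators
\begin{equation}\label{eq:operator}
 \K=Y+\LL,\qquad Y=\partial_t+\B(z)\cdot\nabla_{x,v},\qquad
 \LL=(-\Delta_v)^s,
\end{equation}
where $\B=(\B^x,\B^v)$ is smooth. We identify $h\in\R^n$ with $(0,0,h)$,
so that
\[
 \LL w(z)=\operatorname{p.v.}\int_{\R^n}\bigl(w(z)-w(z+h)\bigr)K(h)\d h,
 \qquad K(h)=c_{n,s}|h|^{-n-2s}.
\]
Only the variable $v$ jumps. The other variables are reached through the
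drift, for which we assume H\"ormander's condition:
\begin{equation}\label{eq:H}\tag{H}
 \partial_{v_1},\dots,\partial_{v_n},Y
 \text{ and their iterated brackets span }\R^{1+d+n}
 \text{ at every point.}
\end{equation}
The basic example is the fractional Kolmogorov operator
\begin{equation}\label{eq:model}
 \partial_t+v\cdot\nabla_x+(-\Delta_v)^s,\qquad d=n,
\end{equation}
which is homogeneous under $(t,x,v)\mapsto(r^{2s}t,r^{1+2s}x,rv)$ and is
the standard linear model for the Boltzmann equation without cutoff.
Condition \eqref{eq:H} also covers Langevin dynamics in a force field,
relativistic transport, and chains of any length driven by stable noise.

Optimal stopping of the associated Markov process, with reward $\varphi$,
leads to an obstacle problem. A typical instance is an American option on
the running average of an asset whose price jumps. If $u+\varphi$ is the
value function and $t$ is the time to maturity, then
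\begin{equation}\label{eq:cauchy}
 \min\{\K u-f,\,u\}=0\quad\text{in }(0,T)\times\R^{d+n},\qquad
 u(0,\cdot)=0,
\end{equation}
with $f=-\K\varphi$. We work in the following local class. Throughout,
$\nabla$ and $D^2$ refer to all variables, including $t$.

\begin{definition}\label{def:solution}
Let $G\subset\R^{1+d+n}$ be open. We write $u\in\mathcal S(G,N)$ if
$u:\R^{1+d+n}\to[0,N]$ is $N$-Lipschitz, $D^2u\ge-N$ in $G$, and
\[
 \K u\ge f\quad\text{in }G,\qquad \K u=f\quad\text{in }G\cap\{u>0\}
\]
in the sense of distributions, for some $f$ with $|\nabla f|\le N$ in $G$.
We set $\Omega_u=\{u>0\}$, $\Lambda_u=\{u=0\}$, and
$\Gamma_u=G\cap\partial\Omega_u$.
\end{definition}

For smooth data the Lipschitz and semiconvexity bounds hold
automatically. If the derivatives of $\B$ are bounded and $\varphi$ is
smooth with compact support in $(x,v)$, then the solution of
\eqref{eq:cauchy} belongs to this class, by
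Proposition~\ref{prop:cauchy}.

When all the space variables jump, the theory is well developed. For the
elliptic problem, Caffarelli, Salsa, and Silvestre \cite{CSS} proved that
solutions are $C^{1+s}$ and that the free boundary is $C^{1,\beta}$ near
regular points. Caffarelli, Ros-Oton, and Serra \cite{CRS} treated general
stable operators by classifying convex blow-ups. For
$\partial_t+(-\Delta)^s$ with a time-independent obstacle, Caffarelli and
Figalli \cite{CF} obtained $C^{1+s}$ regularity in space. The dichotomy
between almost quadratic decay and a $C^{1,\beta}$ free boundary was
proved by Barrios, Figalli, and Ros-Oton \cite{BFR} for $s>1/2$, and by
Figalli, Ros-Oton, and Serra \cite{FRS} for $s=1/2$ and for general
kernels. Svinger and Weidner \cite{SW} recently found the optimal higher
regularity. The classification of blow-ups in \cite{BFR,FRS} uses the
inequality $\partial_tu\ge0$. For moving obstacles, Athanasopoulos,
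Caffarelli, and Milakis \cite{ACM} point out that $\partial_tu$ may jump,
and prove that it is H\"older continuous where the contact set has
positive density from the past.

For hypoelliptic operators, the available results concern second-order
equations. Danielli, Garofalo, and Petrosyan \cite{DGP} treated
sub-Laplacians on groups of step two. For the Kolmogorov operator, which
is \eqref{eq:model} with $s=1$, the optimal intrinsic regularity of
solutions is due to Frentz, Nystr\"om, Pascucci, and Polidoro
\cite{FNPP}. Bowman \cite{Bowman} showed that blow-ups do not depend on
$x$ and obtained a H\"older graph under a thickness condition. Nystr\"om
\cite{Nystrom} improved this to intrinsic $C^{1,\beta}$ regularity. Jeon,
Kim, and Oh \cite{JKO} proved Euclidean $C^{1,\beta}$ regularity for
$d=n=1$ under a cone condition on the solution. The free boundaries in
these results are non-characteristic. To our knowledge, nothing was known
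about the regularity of the free boundary for a degenerate operator of the
form \eqref{eq:operator}, even for \eqref{eq:model} with $n=1$.

\subsection{Main results}

For $p\in\Gamma_u$, let
\[
 \mathcal Q_r(p)=\bigl\{p+tY(p)+(0,x,v):\ |t|<r^{2s},\ |x|<r^2,\
 |v|<r\bigr\}.
\]
We call $p$ \emph{degenerate} if $\sup_{\mathcal Q_r(p)}u=O(r^{2-\eps})$
as $r\to0$ for every $\eps>0$, and \emph{non-degenerate} otherwise. This
is the threshold used in \cite{BFR,FRS}.

\begin{theorem}\label{thm:main}
Let $s\in[1/2,1)$, assume \eqref{eq:H}, and let $u\in\mathcal S(G,N)$.
The non-degenerate points form a relatively open subset of $\Gamma_u$.
Near each of them, $\Gamma_u$ is a Euclidean $C^{1,\beta}$ hypersurface of
$\R^{1+d+n}$ for some $\beta\in(0,1)$, and $\Omega_u$ lies on one side of
it.
\end{theorem}

Let $\nu=(\nu_t,\nu_x,\nu_v)$ be the unit normal pointing into $\Omega_u$.
The hypersurface is characteristic where $\nu_v=0$. Our second result
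shows that these are exactly the non-degenerate points at which smooth fit
fails.

\begin{theorem}\label{thm:growth}
In the setting of Theorem~\ref{thm:main}, let $p$ be non-degenerate.
\begin{enumerate}
\item Suppose that $\nu_v(p)\ne0$. If $s>1/2$, then in $\Omega_u$, near
$p$,
\[
 C^{-1}\dist(\cdot,\Gamma_u)^{1+s}\le u\le C\dist(\cdot,\Gamma_u)^{1+s},
 \qquad |\nabla u|\le C\dist(\cdot,\Gamma_u)^{s}.
\]
If $s=1/2$, then $\nabla u(z)\to0$ as $z\to p$, and
\[
 \sup_{\mathcal Q_r(p)}u=r^{1+\gamma(p)+o(1)},\qquad
 \gamma(p)=\frac12+\frac1\pi\arctan\frac{\nu(p)\cdot Y(p)}{|\nu_v(p)|}.
\]
\item Suppose that $\nu_v(p)=0$. Then the integral $\LL u(p)$ converges
absolutely, $a=\LL u(p)-f(p)$ is positive, and, as $r\to0$,
\[
 r^{-2s}u\bigl(p+r^{2s}tY(p)+rv\bigr)\longrightarrow a\max\{-t,0\}
\]
locally uniformly in $(t,v)$.
\end{enumerate}
\end{theorem}

Case (ii) does not occur in the problem studied in \cite{CF,BFR,FRS}. In
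the presence of transport it does occur, and it lowers the regularity of
solutions. For $s>1/2$ we write $C^{2s}=C^{1,2s-1}$.

\begin{theorem}\label{thm:optimal}
Let $s\in(1/2,1)$. Every $u\in\mathcal S(G,N)$ is $C^{2s}$ in $v$, locally
uniformly in $G$. This is optimal. For the operator \eqref{eq:model} and
every $n\ge1$, there is a time-independent obstacle
$\varphi\in C_c^\infty(\R^{2n})$ for which the solution of
\eqref{eq:cauchy} with $T=2$ has a point $p$ as in
Theorem~\ref{thm:growth}\textnormal{(ii)}. For every $\eps>0$, this
solution fails to be uniformly $C^{2s+\eps}$ in $v$ in each neighborhood
of $p$.
\end{theorem}

\subsection{Discussion of the proof}

After adding variables, we may rescale $\K$ about any point so that it
converges to one homogeneous model. At a non-degenerate point the
rescalings $u_k$ of $u$ converge to a convex function $U(t,v)$. The time
derivative of $U$ comes from $Yu$, which has no sign even if
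$\partial_tu\ge0$. The classification in \cite{BFR,FRS} is therefore not
available, and $U=\max\{-t,0\}$ is a possible limit. We prove a few
structural properties shared by all limits, and these turn out to be
enough.

The normal is determined by quotients of Euclidean derivatives of $u$.
These derivatives satisfy
\begin{equation}\label{eq:commutator}
 \K\,\partial_\xi u=\partial_\xi f-\partial_\xi\B\cdot\nabla_{x,v}u
 \qquad\text{in }\Omega_u,
\end{equation}
and they need not vanish continuously on $\Gamma_u$. In local obstacle
problems, $Aw-u$ is a strict supersolution when $w$ is a derivative of $u$
at a small scale. This is the classical route to directional monotonicity
\cite{Caffarelli}, adapted to the Kolmogorov operator in \cite{Bowman}.
Nystr\"om \cite[Section~5]{Nystrom} used the same function to absorb
commutator sources in an oscillation estimate for derivative quotients,
and we use his technique here. In our problem $f$ has no prescribed sign,
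and its rescalings may be unbounded. However, for a suitable cutoff $\chi$
the tail of $u_k$ compensates for $f$, and
\[
 \K_k(\chi u_k)\le-c<0\qquad\text{in }\Omega_{u_k},
 \text{ near the origin},
\]
where $\K_k$ is the rescaled operator. This holds whether or not the limit
is characteristic. The barrier $Aw-\chi u_k$ then absorbs both the sources
in \eqref{eq:commutator} and the tails, and it requires no information on
the shape of $\Omega_u$.

We have no boundary Harnack inequality to quote for \eqref{eq:operator}.
Moreover, its strong maximum principle propagates positivity only in
certain $x$-directions. We prove a Liouville theorem which shows that
limits of derivatives do not depend on $x$. Positivity then follows from
the fractional heat equation, and the barrier turns it into a decay of
oscillation.

\subsection{Organization of the paper}

Section~\ref{sec:geometry} introduces the lifted geometry, and
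Section~\ref{sec:prelim} contains the linear tools and the existence
result. Blow-ups are studied in Section~\ref{sec:blowup}. The Liouville
theorem and the barrier argument are in Section~\ref{sec:derivatives}, and
the oscillation estimate is in Section~\ref{sec:oscillation}. We prove
Theorem~\ref{thm:main} in Section~\ref{sec:normal}, and
Theorems~\ref{thm:growth} and~\ref{thm:optimal} in
Section~\ref{sec:growth}. Section~\ref{sec:remarks} describes what remains
open.

\section{Lifting and intrinsic geometry}\label{sec:geometry}

The following lemma is a weighted form of the Rothschild--Stein lifting
\cite{RothschildStein}. The proof follows Goodman \cite{Goodman}.

\begin{lemma}\label{lem:lifting}
Let $p_0\in G$. There are a neighborhood $G_0$ of $p_0$, an integer $D$,
exponents $\mathsf d_1,\dots,\mathsf d_D\ge2$, and a polynomial vector
field
\begin{equation}\label{eq:Y0}
 Y_0=\partial_t+\sum_{i=1}^DP_i(t,x_1,\dots,x_{i-1},v)\,\partial_{x_i}
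 \qquad\text{on }\R^{1+D+n}
\end{equation}
which satisfies \eqref{eq:H} and is homogeneous of degree $2s$ under
\[
 \delta_r(t,x,v)=(r^{2s}t,r^{\mathsf d_1}x_1,\dots,r^{\mathsf d_D}x_D,rv),
\]
such that the following holds. For each $p\in G_0$ there are a submersion
$\Pi_p$ into $\R^{1+d+n}$ and a vector field $Y_p$ with $t$-component $1$,
defined in a fixed neighborhood of $0\in\R^{1+D+n}$ and smooth in $(p,z)$,
with these properties.
\begin{enumerate}
\item $\Pi_p(0)=p$, $\partial_t\Pi_p(0)=Y(p)$, and
$\Pi_p(t,x,v)=\Pi_p(t,x,0)+v$.
\item $Y_p(w\circ\Pi_p)=(Yw)\circ\Pi_p$ for all smooth $w$.
\item The fields $Y_{p,r}$ defined by
$Y_{p,r}(w\circ\delta_r)=r^{2s}(Y_pw)\circ\delta_r$ converge to $Y_0$ in
$C^1_{\mathrm{loc}}$ as $r\to0$, uniformly in $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The affine map $(t,x,v)\mapsto p+(t,x,v+t\B^v(p))$ preserves $\LL$ and the
form of $Y$. We may thus assume that $p=0$ and $\B^v(0)=0$. Put
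$V=\partial_t+\B^x\cdot\nabla_x$, and for each multi-index $\iota$ let
$V_\iota=\partial_v^\iota V|_{v=0}/\iota!$, a vector field on $\R^{1+d}$.
The $C^\infty$-module generated by the $\partial_{v_i}$ and by the
iterated brackets of the fields $\partial_v^\iota V$ contains $Y$ and is
closed under brackets. By \eqref{eq:H}, there is therefore $j_0$ such that
the brackets of length at most $j_0$ of the $V_\iota$ with
$|\iota|\le j_0$ span $\R^{1+d}$ at the origin. The same brackets serve
for all $p$ near $p_0$. Set $j=j_0(j_0+2)$.

Consider the free nilpotent Lie algebra of step $j$ with generators
$X_\iota$, $|\iota|\le j$, and give $X_\iota$ the weight $2s+|\iota|$.
Choose a basis $X_I$ of iterated brackets, ordered by weight, and let
$V_I$ be the same brackets of the $V_\iota$. Let $\zeta=(t,x)$ be
exponential coordinates on the group, where $t$ is the coefficient of
$X_0$. Let $\mathsf d_i\ge1+2s$ be the weight of $x_i$. Regard the $X_I$
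as left-invariant fields and define
\[
 Y_0=\sum_{|\iota|\le j}v^\iota X_\iota,\qquad
 \Theta(\zeta)=\exp\Bigl(\sum\zeta_IV_I\Bigr)(0),\qquad
 \Pi_p(\zeta,v)=(\Theta(\zeta),v).
\]
The field $Y_0$ is homogeneous, which forces the triangular form
\eqref{eq:Y0}. It satisfies \eqref{eq:H}, because $Y_0$ and its
$v$-derivatives span the generators. Property (i) is immediate, and the
$t$-component of $\Theta$ is $t$. Since $\partial_{\zeta_I}\Theta(0)=V_I(0)$,
there is a set $\mathcal I$ of $d$ indices with $\mathsf d_i\le j$ such
that the vectors $\partial_{x_i}\Theta$, $i\in\mathcal I$, form a basis of
$\{0\}\times\R^d$ near the origin. In particular, $\Pi_p$ is a submersion.

Let $\|z\|=\max\{|t|^{1/2s},|x_i|^{1/\mathsf d_i},|v|\}$. With
$Z=\sum\zeta_IV_I$, the differential of the exponential map is
\[
 \partial_{\zeta_I}\Theta(\zeta)
 =\Bigl(\sum_{l<j}\frac{(-\operatorname{ad}Z)^l}{(l+1)!}V_I\Bigr)
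 (\Theta(\zeta))+O(|\zeta|^j).
\]
On the group, $\partial_{\zeta_I}$ equals the same sum with $X$ in place
of $V$. Every linear relation among brackets of the $X_\iota$ of length at
most $j$ also holds for the $V_\iota$. Expanding $X_\iota$ in the
$\partial_{\zeta_I}$, we find that $X_\iota\Theta-V_\iota\circ\Theta$ is
$O(|\zeta|^j)$ plus a combination of brackets of lengths $l>j$. The
coefficient of such a bracket is homogeneous of degree $l-1$ when each
$\zeta_I$ is assigned the length of $X_I$. Since lengths do not exceed
weights, $X_\iota\Theta=V_\iota\circ\Theta+O(\|\zeta\|^j)$. Taylor's
formula in $v$ now gives
\[
 V\circ\Pi_p-Y_0\Theta=\sum_{i\in\mathcal I}c_i\,\partial_{x_i}\Theta,
 \qquad c_i\text{ smooth},\quad c_i=O(\|z\|^j).
\]
Thus $Y_p=Y_0+\sum_{i\in\mathcal I}c_i\partial_{x_i}
+(\B^v\circ\Pi_p)\cdot\nabla_v$ satisfies (ii). The coefficients of
$Y_{p,r}-Y_0$ are $r^{2s-\mathsf d_i}c_i\circ\delta_r$ and
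$r^{2s-1}\B^v\circ\Pi_p\circ\delta_r$. By Taylor's formula they are
$O(r^{2s})$ in $C^1_{\mathrm{loc}}$, which proves (iii).
\end{proof}

We put $Q_r=\{\|z\|<r\}\subset\R^{1+D+n}$ and $\K_0=Y_0+\LL$. Let
$u\in\mathcal S(G,N)$ and $p\in\Gamma_u\cap G_0$. By (i), $u\circ\Pi_p$ is
defined for all $v$, and $\LL(u\circ\Pi_p)=(\LL u)\circ\Pi_p$. We multiply
$u\circ\Pi_p$ by a fixed cutoff in $(t,x)$ and call the result $\tilde u$
a \emph{centered solution}. It belongs to $\mathcal S(Q_{2r_0},N')$ for
the operator $Y_p+\LL$, and $0\in\Gamma_{\tilde u}$. Here $r_0$ and $N'$
are independent of $u$ and $p$, once $p_0$ and $N$ are fixed. Since
$\Pi_p(z)=p+tY(p)+v+O(r^2)$ in $Q_r$,
\begin{equation}\label{eq:m}
 m(r):=\sup_{Q_r}\tilde u=\sup_{\mathcal Q_r(p)}u+O(r^2).
\end{equation}
With $\mathsf d_*=\max_i\mathsf d_i$, we also have, for small $r$,
\begin{equation}\label{eq:balls}
 B_{cr^{\mathsf d_*}}(p)\subset\Pi_p(Q_r)\subset B_{Cr}(p).
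\end{equation}

\section{Preliminaries on the linear equation and the obstacle problem}
\label{sec:prelim}

In this section $\K$ is any operator of the form \eqref{eq:operator}, and
\eqref{eq:H} is assumed only where stated. All functions are
\emph{sublinear}, meaning that $|w|\le C(1+|z|)^\gamma$ for some
$\gamma<1$. Then $\K w$ is a well-defined distribution. Pointwise
inequalities between measurable functions hold almost everywhere, and
suprema are essential suprema. We write $w^\pm=\max\{\pm w,0\}$.

\subsection{Comparison}

\begin{lemma}\label{lem:comparison}
\leavevmode
\begin{enumerate}
\item If $\K w\le a$ in $G$ for a constant $a\ge0$, then $\K w^+\le a$ in
$G$. If $w$ is continuous, it suffices to assume the inequality in
$G\cap\{w>0\}$.
\item Let $T\le\infty$, let $O\subset\{t<T\}$ be bounded and open, and let
$\K w\le0$ in $O$. Suppose that for every $\delta>0$ we have $w\le\delta$
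in a neighborhood of $\{t<T\}\setminus O$. Then $w\le0$ in $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Friedrichs' commutator lemma, the mollifications of $w$ satisfy
$\K w_\eps\le a+e_\eps$, where $e_\eps$ is locally bounded, uniformly in
$\eps$, and tends to zero in $L^1_{\mathrm{loc}}$. For smooth convex
$\phi$ with $0\le\phi'\le1$, we have
$\K\phi(w_\eps)\le\phi'(w_\eps)\K w_\eps$. Let $\eps\to0$, and then let
$\phi$ tend to the positive part. This proves the first assertion.

A nonnegative function satisfies $\K w\le0$ in any open set where it
vanishes. If $w$ is continuous, it follows that $\K(w-\delta)^+\le a$ both
in $G\cap\{w>0\}$ and in $G\cap\{w<\delta\}$, hence in $G$. This gives the
second assertion. In (ii), the same observation shows that
$W=(w-\delta)^+$ satisfies $\K W\le0$ in $\{t<T\}$. Its support is
bounded, so integration in $(x,v)$ gives
$\frac{\mathrm d}{\mathrm dt}\int W\le C\int W$. Hence $W=0$.
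\end{proof}

We also recall the classical one-dimensional formula: for $0<a<2s$ and
$y>0$,
\begin{equation}\label{eq:power}
 (-\Delta)^s(y^+)^a=c_ay^{a-2s},\qquad
 c_a=\pi^{-1}\Gamma(1+a)\Gamma(2s-a)\sin\pi(s-a).
\end{equation}
Thus $c_s=0$ and $c_a<0$ for $a>s$. If $s=1/2$, then $c_a=a\cot\pi a$.

\subsection{Compactness}

Let $S$ be the stable process with generator $-\LL$, and suppose that $\B$
is smooth and globally Lipschitz. The solution of
\[
 Z_\sigma=z-\int_0^\sigma Y(Z_\tau)\d\tau+S_\sigma
\]
has generator $-\K$. If $w$ is bounded and $\K w\le a$ in a strip
$I\times\R^{d+n}$, then
\begin{equation}\label{eq:dynkin}
 w(z)\le\mathbb E\,w(Z_\sigma)+a\sigma
 \qquad\text{for a.e. }z\text{ with }[t-\sigma,t]\subset I.
\end{equation}
This follows from Dynkin's formula for $w_\eps$ and dominated convergence,
because $z\mapsto Z_\sigma$ is a diffeomorphism for each path of $S$. Let
$\pi_{z,\eps}$ be the average over $\sigma\in(0,\eps)$ of the laws of
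$Z_\sigma$.

For a fixed time-independent drift, the existence of densities and the
strong Feller property under H\"ormander's condition were proved by Zhang
\cite{Zhang} and by Dong, Peng, Song, and Zhang \cite{DPSZ}. We need to
vary the drift, so we include a proof. It uses subordination, as those
papers do.

\begin{lemma}\label{lem:TV}
Let $\B_k\to\B$ in $C^1$, where all the drifts are smooth and have a
common compact support. Let $z_k\to z$, and suppose that $Y$ satisfies
\eqref{eq:H} at $z$. Then $\pi_{z,\eps}$ is absolutely continuous, and the
measures $\pi^k_{z_k,\eps}$ associated with $\B_k$ converge to it in total
variation.
\end{lemma}

\begin{proof}
Write $Z_\sigma=(t-\sigma,y_\sigma)$. Since translations are continuous in
$L^1$, it suffices to prove the same assertions for the law of $y_\sigma$,
with $\sigma>0$ fixed. Let $J$ solve
$\dot J_\tau=-\nabla_{x,v}\B(Z_\tau)J_\tau$ with $J_0=\mathrm{Id}$.

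\emph{Step 1: almost surely, the vectors $J_\tau^{-1}\partial_{v_i}$,
$0\le\tau<\sigma$, span $\R^{d+n}$.} Almost every path has two properties.
In every time interval, the directions of the jumps are dense in the
sphere. For every rational $\tau$,
$\liminf_{\delta\downarrow0}|S_{\tau+\delta}-S_\tau|^2/\delta=0$, since
$s<1$. Fix such a path, and let $\ell$ be orthogonal to all the vectors in
question. Let $\mathcal V$ be the set of smooth fields $V$ without
$t$-component such that $\ell\cdot J_\tau^{-1}V(Z_\tau)=0$ on
$[0,\sigma)$. It contains the $\partial_{v_i}$.

Let $V\in\mathcal V$. At each jump time,
$\ell\cdot J_\tau^{-1}(V(Z_\tau)-V(Z_{\tau-}))=0$. Divide by the size of
the jump, and let the jump times decrease to a given time while the
directions tend to $e_i$. The sizes tend to zero by right continuity, so
$\partial_{v_i}V\in\mathcal V$. Using this, Taylor's formula gives
\[
 0=\ell\cdot J_{\tau+\delta}^{-1}V(Z_{\tau+\delta})
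 =-\delta\,\ell\cdot J_\tau^{-1}[Y,V](Z_\tau)+o(\delta)
 +O(|S_{\tau+\delta}-S_\tau|^2).
\]
Hence $\ell\cdot J_\tau^{-1}[Y,V](Z_\tau)$ vanishes for rational $\tau$,
and $[Y,V]\in\mathcal V$ by right continuity. Thus $\mathcal V$ contains
all iterated brackets, and \eqref{eq:H} at $\tau=0$ gives $\ell=0$.

\emph{Step 2: reduction to finitely many variables.} Write
$S_\tau=W_{L_\tau}$, where $W$ is a Brownian motion and $L$ is an
independent, strictly increasing subordinator. Put $\tau_i=i\sigma/j$,
$g_i=S_{\tau_i}-S_{\tau_{i-1}}$, and
\[
 h_i(\tau)=\frac{L_{\tau\wedge\tau_i}-L_{\tau\wedge\tau_{i-1}}}
 {L_{\tau_i}-L_{\tau_{i-1}}},\qquad S=S^\perp+\sum_{i=1}^jh_ig_i.
\]
By the Brownian bridge decomposition, $g=(g_i)$ is a non-degenerate
Gaussian vector conditionally on $(L,S^\perp)$. Given $(L,S^\perp)$, the
endpoints for $\B_k$ and $\B$ are functions $\Phi_k(g)$ and $\Phi(g)$, and
$\Phi_k\to\Phi$ in $C^1_{\mathrm{loc}}$ by Gronwall's inequality. The
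derivative of $\Phi$ with respect to the $l$-th component of $g_i$ is
\[
 J_\sigma\int_0^\sigma J_\tau^{-1}\partial_{v_l}\d h_i(\tau)
 =J_\sigma J_{\tau_i}^{-1}\partial_{v_l}+O(1/j).
\]
By Step 1, the probability $\eps_j$ that $D\Phi(g)$ is not surjective
tends to zero as $j\to\infty$. Near a point where it is surjective, we
complete $\Phi$ and $\Phi_k$ to diffeomorphisms by the same linear
functions. The change of variables formula shows that the images under
$\Phi_k$ of a continuous density supported there converge in $L^1$ to its
image under $\Phi$. Use a partition of unity and integrate in
$(L,S^\perp)$. We find that the singular part of the law of $y_\sigma$ has
mass at most $\eps_j$, and that the upper limit of the total variation
distances is at most $2\eps_j$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $\K_k=Y_k+\LL$, where $Y_k\to Y$ in $C^1_{\mathrm{loc}}(G)$ and $Y$
satisfies \eqref{eq:H} in $G$. Let the functions $w_k$ be uniformly
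sublinear.
\begin{enumerate}
\item If $w_k\ge0$, $\K_kw_k\le C$ in $G$, and $w_k\to0$ a.e. in $G$, then
$w_k\to0$ in $L^\infty_{\mathrm{loc}}(G)$.
\item If $|\K_kw_k|\le C$ in $G$, then a subsequence converges in
$L^\infty_{\mathrm{loc}}(G)$ to a continuous function.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\K_kw_k\le C$, and let $O$ be a ball with $3O\Subset G$. Cut
off the drifts outside $3O$. Take $C_0\ge\sup_k\sup_O|w_k|$, and a smooth
sublinear $\Psi$ with $\Psi=0$ in $O$ and $\Psi\ge w_k+C_0$ outside $2O$.
By Lemma~\ref{lem:comparison}, $\K_k(w_k+C_0-\Psi)^+\le C'$ in the whole
space. Apply \eqref{eq:dynkin} and average in $\sigma$. The probability of
leaving $O$ from $\frac12O$ before time $\eps$ tends to zero uniformly, so
\begin{equation}\label{eq:mean}
 w_k(z)\le\int_Ow_k\d\pi^k_{z,\eps}+o(1)\qquad\text{in }\tfrac12O,
\end{equation}
where $o(1)\to0$ as $\eps\to0$, uniformly in $k$ and $z$. Suppose that
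$w_k\to w$ weakly-$*$ in $L^\infty(O)$. By Lemma~\ref{lem:TV}, the
integrals in \eqref{eq:mean} converge uniformly in $\frac12O$ to the
continuous function $z\mapsto\int_Ow\d\pi_{z,\eps}$. This proves (i). For
(ii), apply the same argument to $w_k$ and $-w_k$.
\end{proof}

\subsection{The derivative equations}

\begin{lemma}\label{lem:derivative}
Let $u\in\mathcal S(G,N)$, $G'\Subset G$, and $w=\partial_\xi u$. For
small $\tau>0$, put $w^\tau=(u(\cdot+\tau\xi)-u)/\tau$. Then
$w^\tau\ge0$ on $\Lambda_u$, and
\begin{gather*}
 \K w^\tau\ge-C|\xi|\quad\text{and}\quad|\K w|\le C|\xi|
 \quad\text{in }G'\cap\Omega_u,\\
 \K w^\pm\le C|\xi|\quad\text{in }G',
\end{gather*}
where $C$ depends only on $N$ and a local bound for $\nabla\B$.
\end{lemma}

\begin{proof}
We have
\[
 \K\bigl(u(\cdot+\tau\xi)\bigr)=(\K u)(\cdot+\tau\xi)
 +\bigl(\B-\B(\cdot+\tau\xi)\bigr)\cdot\nabla_{x,v}u(\cdot+\tau\xi)
 \ge f-C\tau|\xi|.
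\]
This gives the first inequality. Since $\{w^\tau<0\}\subset\Omega_u$,
Lemma~\ref{lem:comparison} gives $\K(w^\tau)^-\le C|\xi|$ in $G'$. Now let
$\tau\to0$, for both $\xi$ and $-\xi$.
\end{proof}

\subsection{The Cauchy problem}

\begin{proposition}\label{prop:cauchy}
Suppose that all derivatives of $\B$ of positive order are bounded, that
$f$ is bounded with all its derivatives, and that
$N_0=\|f\|_{C^2}+\|\B\cdot\nabla_{x,v}f\|_{L^\infty}<\infty$. Then
\eqref{eq:cauchy} has a unique bounded Lipschitz solution. Extended
constantly in time, it belongs to $\mathcal S((0,T)\times\R^{d+n},N)$,
where $N$ depends only on $N_0$, $T$, and $\K$.
\end{proposition}

\begin{proof}
We penalize, as in \cite{CF,BFR}. Let $\phi\not\equiv0$ be smooth, convex,
zero on $[0,\infty)$, and affine near $-\infty$. Multiply $\B$ by a cutoff
at scale $1/\eps$ in $(x,v)$. This keeps $\nabla\B$, $D^2\B$, and
$\B\cdot\nabla_{x,v}f$ uniformly bounded for $0\le t\le T$. The problem
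$\K u=f+\phi(u/\eps)$, $u(0,\cdot)=0$, has a solution with bounded
derivatives of all orders, obtained by iteration in Duhamel's formula. The
maximum principle gives $-C\eps\le u\le TN_0$.

At $t=0$ we have $u_t=f$ and $u_{tt}=f_t-\B\cdot\nabla_{x,v}f-\LL f$, so
$|\nabla u|+|D^2u|\le CN_0$ there. With $c=-\eps^{-1}\phi'(u/\eps)\ge0$
and $|\xi|=1$,
\begin{align*}
 (\K+c)u_\xi&=f_\xi-\B_\xi\cdot\nabla_{x,v}u,\\
 (\K+c)u_{\xi\xi}&\ge f_{\xi\xi}-\B_{\xi\xi}\cdot\nabla_{x,v}u
 -2\B_\xi\cdot\nabla_{x,v}u_\xi.
\end{align*}
The first equation, the maximum principle, and Gronwall's inequality bound
$\nabla u$. In the second, take for $\xi$ an eigenvector for the least
eigenvalue $\lambda$ of $D^2u$ at the point considered. Then
$\nabla u_\xi=\lambda\xi$ there, and the same argument bounds $\lambda$
from below. These bounds are independent of $\eps$, so a subsequence
converges to a solution in $\mathcal S$. If $u,u'$ are two solutions, then
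$\K(u-u')^+\le0$ by Lemma~\ref{lem:comparison}, and \eqref{eq:dynkin}
gives $u\le u'$.
\end{proof}

\section{Blow-up reduction and structure of global limits}
\label{sec:blowup}

\subsection{Global limits}

Put $\HH=\partial_t+\LL$ and fix $\kappa\in(2s,2)$. We use $\delta_r$,
$\|\cdot\|$, and $Q_r$ also in the variables $(t,v)$ alone. Suppose that
$|w|\le C(1+\|z\|)^\gamma$ with $\gamma<1$. If $\HH w=0$ in a time strip,
then $w(t)=e^{-\sigma\LL}w(t-\sigma)$ there, and subsolutions satisfy the
corresponding inequality. Differentiating this formula gives
$|\nabla_vw|\le C\sigma^{(\gamma-1)/2s}$ for large $\sigma$. Hence
\begin{equation}\label{eq:liouville}
 \HH w=0\text{ in }\{t<T\}\quad\Longrightarrow\quad
 w\text{ is constant in }\{t<T\}.
\end{equation}

\begin{definition}
The class $\mathcal G$ consists of the convex functions
$U:\R^{1+n}\to[0,\infty)$ such that $U(0)=0$, $U\not\equiv0$,
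$U\le C(1+\|z\|)^\kappa$, and
\begin{equation}\label{eq:global}
 \HH\nabla U=\nabla\mu
\end{equation}
for a Radon measure $\mu\ge0$ supported in $\Lambda_U$.
\end{definition}

By convexity, $|\nabla U|\le C(1+\|z\|)^{\kappa-1}$, so \eqref{eq:global}
makes sense. We will use two facts about a finite convex function. If it
is bounded on a ray, it is non-increasing in the direction of that ray. In
particular, if it is constant on one line, it is constant on all parallel
lines.

\begin{lemma}\label{lem:mu}
Let $U\in\mathcal G$. Then $\mu\in L^\infty_{\mathrm{loc}}$, the set
$\Int\Lambda_U$ is nonempty, and $\mu$ is continuous and positive there.
Moreover, $\mu$ does not vanish identically in $\{t>0\}$.
\end{lemma}

\begin{proof}
Let $\chi\in C_c^\infty$ equal $1$ in an open set $O$. In $O$, the
distribution $\mu-\HH(\chi U)$ has the locally bounded gradient
$\LL\nabla((1-\chi)U)$. Also, $\HH(\chi U)$ is locally bounded above in
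$O$, by convexity. Hence $\mu\in L^\infty_{\mathrm{loc}}$.

Suppose that $\mu=0$ in $\{t>0\}$. There $U$ is smooth,
$U_{tt}=-\LL U_t$, and $\nabla_vU_t=-\LL\nabla_vU$. Fix $t>0$, and put
$g=\Delta_vU(t,\cdot)\ge0$ and $\sigma=2s-1$. The divergence theorem gives
\begin{equation}\label{eq:g}
 \int_{B_R}g\le CR^{n+\kappa-2},\qquad R\ge1.
\end{equation}
By the two equations, the Fourier transform of
$U_{tt}+(-\Delta)^\sigma g$ is supported at the origin, so this
distribution is a polynomial in $v$. Test it against $R^{-n}\phi(v/R)$,
with $\phi\in C_c^\infty$ arbitrary. The two terms contribute
$O(R^{\kappa-1-2s})$ and $O(R^{\kappa-2-2\sigma})$, so the polynomial is
zero. Thus $(-\Delta)^\sigma g=-U_{tt}\le0$. If $\sigma=0$, this gives
$g=0$. If $\sigma>0$, it gives $g\le e^{-\lambda(-\Delta)^\sigma}g$, and
the right side tends to zero as $\lambda\to\infty$, by \eqref{eq:g}.

Hence $U(t,\cdot)$ is affine and nonnegative, so it is constant. By
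convexity, $U=U(t)$ everywhere. Now \eqref{eq:global} gives $U'=\mu+a$,
where $a\ge0$ is the slope of $U$ for $t>0$. So $U'\ge a\ge0$ on $\R$.
Since $U\ge0=U(0)$, this forces $a=0$ and $U\equiv0$, a contradiction.

It follows that the convex set $\Lambda_U$ has positive measure, hence
interior points. In its interior, $\nabla\mu(z)=-\int\nabla U(z+h)K(h)\d h$,
so $\mu$ is concave there. A nonnegative concave function on an open
convex set is either positive or identically zero.
\end{proof}

\begin{proposition}\label{prop:global}
Let $U\in\mathcal G$.
\begin{enumerate}
\item There is $b\in\R^n$, equal to $0$ if $s>1/2$, such that
\begin{equation}\label{eq:monotone}
 -\partial_tU+b\cdot\nabla_vU\ge0.
\end{equation}
\item There is $\xi=(\xi_t,\xi_v)$ with $\xi_t\le0$ such that
$\partial_\xi U\ge0$ and $\partial_\xi U\not\equiv0$.
\item Either $U=a(t-t_1)^-$ with $a>0$, or $\Int\Lambda_U$ meets every
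hyperplane $\{t=\mathrm{const}\}$. In the second case there is $e\in\R^n$
such that
\begin{equation}\label{eq:horizontal}
 |\nabla U|\le e\cdot\nabla_vU\qquad\text{near the origin.}
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We use the blow-down argument of \cite{CRS,BFR}. Let $m(R)=\sup_{Q_R}U$,
and choose $R_j\ge j$ with
$R_j^{-\kappa}m(R_j)\ge\frac12\sup_{R\ge j}R^{-\kappa}m(R)$. The functions
$U\circ\delta_{R_j}/m(R_j)$ are at most $2R^\kappa$ in $Q_R$ for $R\ge1$.
A subsequence converges to a convex function $U_\infty$ with
$\sup_{Q_1}U_\infty=1$. The associated measures have convergent gradients
and vanish on a fixed ball, so they converge as distributions. Hence
$U_\infty\in\mathcal G$, and its measure $\mu_\infty$ is supported in the
upper limit of the sets $\delta_{1/R_j}\Lambda_U$.

Let $s=1/2$. This limit is then the recession cone of $\Lambda_U$. By
Lemma~\ref{lem:mu} applied to $U_\infty$, the cone has an interior point
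$(1,-b)$. Therefore $-\partial_tU+b\cdot\nabla_vU\ge c|\nabla U|$, which
gives (i) and (ii).

Let $s>1/2$. If $(T,0)\notin\Lambda_U$ for some $T>0$, a separating
hyperplane gives $\Lambda_U\subset\{t\le T+b'\cdot v\}$ for some $b'$.
Since $2s>1$, the measure $\mu_\infty$ is then supported in $\{t\le0\}$,
contrary to Lemma~\ref{lem:mu}. Thus $\partial_tU\le0$. This proves (i),
and also (ii) unless $\partial_tU\equiv0$. In that case
$\Lambda_U=\R\times\Lambda'$, and Lemma~\ref{lem:mu} for $U_\infty$ shows
that the recession cone of $\Lambda'$ has an interior point $-\xi_v$. We
take $\xi=(0,\xi_v)$.

By (i), the times met by $\Int\Lambda_U$ form an interval $(t_1,\infty)$.
If $t_1>-\infty$, then $\mu=0$ in $\{t<t_1\}$, and $U$ is affine there by
\eqref{eq:liouville}. Being nonnegative, it is independent of $v$ there,
and hence everywhere. So $U=a(t-t_1)^-$. If $t_1=-\infty$, then
$\Lambda_U$ contains a ball $B_\rho((0,-e'))$. Convexity gives
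$\nabla U(z)\cdot(z-z')\ge0$ for all $z'$ in this ball. It follows that
$e'\cdot\nabla_vU(z)\ge(\rho-|z|)|\nabla U(z)|$.
\end{proof}

\subsection{Blow-up sequences}

Let $u^k$ be centered solutions, let $m_k(r)=\sup_{Q_r}u^k$, and let
$r_k\to0$. We call
\[
 u_k=\frac{u^k\circ\delta_{r_k}}{m_k(r_k)}
\]
a \emph{blow-up sequence} if, for some $A$ independent of $k$,
\begin{equation}\label{eq:blowup}
 m_k(r_k)\ge A^{-1}r_k^\kappa,\qquad
 m_k(Rr_k)\le AR^\kappa m_k(r_k)\quad\text{for }R\ge1.
\end{equation}
The rescaled operators $\K_k=Y_k+\LL$ satisfy $Y_k\to Y_0$ in
$C^1_{\mathrm{loc}}$. In $Q_{2r_0/r_k}$ we have $\K_ku_k=f_k+\mu_k$, where
$f_k=r_k^{2s}f^k\circ\delta_{r_k}/m_k(r_k)$, and $\mu_k\ge0$ vanishes in
$\Omega_{u_k}$. From now on, functions and sets in $\R^{1+n}$ are also
regarded as $x$-independent objects in $\R^{1+D+n}$.

\begin{proposition}\label{prop:blowup}
A blow-up sequence satisfies $|\nabla u_k|\le C(1+\|z\|)^{\kappa-1}$. A
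subsequence converges locally uniformly to some $U\in\mathcal G$ with
$\sup_{Q_1}U=1$, and the following statements hold for large $k$.
\begin{enumerate}
\item The function $u_k$ vanishes on any given compact subset of
$\Int\Lambda_U$. In particular, $0\in\partial\Lambda_U$.
\item There are $\theta,c>0$ and $\chi\in C_c^\infty$, independent of $k$,
with $0\le\chi\le1$ and $\chi=1$ in $Q_{2\theta}$, such that
\begin{equation}\label{eq:strict}
 \K_k(\chi u_k)\le-c\qquad\text{in }\Omega_{u_k}\cap Q_{2\theta}.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
In $Q_\rho$ we have
\[
 \rho|\nabla_vu^k|+\rho^{2s}|\partial_tu^k|
 \le C\bigl(m_k(2\rho)+\rho^\kappa\bigr).
\]
This follows from semiconvexity if $\rho\le r_0$, and from the Lipschitz
bound otherwise. By \eqref{eq:blowup},
$|\nabla_vu_k|\le CR^{\kappa-1}$ and $|\partial_tu_k|\le CR^{\kappa-2s}$
in $Q_R$, for $R\ge1$. Since $\mathsf d_i\ge2$ and $2s\ge1$, the
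quantities $|\nabla_xu_k|$, $|\nabla f_k|$, and the negative part of
$D^2u_k$ are $O(r_k^{2-\kappa})$. Hence a subsequence converges to a
convex function $U(t,v)$, and $Y_ku_k-\partial_tu_k\to0$ locally
uniformly. It follows that $\nabla\mu_k\to\HH\nabla U$. As $\mu_k$
vanishes on compact subsets of $\Omega_U$ for large $k$, we get
$\mu_k\to\mu$ and $U\in\mathcal G$.

Let $\chi\in C_c^\infty$, with $0\le\chi\le1$, equal $1$ in an open set
$O$. In $O$,
\begin{equation}\label{eq:F}
 \K_k(\chi u_k)=\mu_k-F_k,\qquad
 F_k(z)=-f_k(z)-\int\bigl((1-\chi)u_k\bigr)(z+h)K(h)\d h.
\end{equation}
By the gradient bounds, the $F_k$ are locally uniformly Lipschitz in $O$.
They converge as distributions, hence locally uniformly, to the continuous
function $F=\mu-\HH(\chi U)$. In $O\cap\Int\Lambda_U$,
\begin{equation}\label{eq:Flimit}
 F(z)=\mu(z)+\int(\chi U)(z+h)K(h)\d h.
\end{equation}

To prove (i), take $\chi$ supported in $\Int\Lambda_U$ and a ball
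$O'\Subset O$. By Lemma~\ref{lem:mu}, $\K_k(\chi u_k)\le-c$ in
$O'\cap\Omega_{u_k}$. Also $\chi u_k\to0$ uniformly. Let $\Psi\ge0$ be
smooth, with $\Psi=0$ in $\frac14O'$ and $\Psi=1$ outside $\frac12O'$. For
small $\eps$ and large $k$, Lemma~\ref{lem:comparison}(ii) applies to
$\chi u_k-\eps\Psi$ in $O'\cap\Omega_{u_k}$. It gives $u_k=0$ in
$\frac14O'$. Since $0\in\Gamma_{u_k}$, we also get $0\notin\Int\Lambda_U$.

For (ii), it suffices to find $\chi$ with $F(0)>0$. If $U=t^-$, then
$\mu=1$ in $\{t>0\}$, and \eqref{eq:Flimit} gives $F(0)=1$ whenever
$0\in O$. Otherwise we are in the second case of
Proposition~\ref{prop:global}(iii). Then $U(0,\cdot)\not\equiv0$, since
otherwise $U$ would be independent of $v$ and would vanish at every time.
Letting $z\to0$ in \eqref{eq:Flimit}, we obtain
$F(0)\ge\int(\chi U)(h)K(h)\d h$, which is positive if $O$ is large.
\end{proof}

\section{Limits of derivatives and the barrier argument}
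\label{sec:derivatives}

In this section $u_k\to U$ is as in Proposition~\ref{prop:blowup}. A
sequence $w_k=(\partial_{\xi_k}u^k)\circ\delta_{r_k}$ is called
\emph{admissible} if
\begin{equation}\label{eq:admissible}
 r_k^{2s}|\xi_k|\to0,\qquad |w_k|\le C(1+\|z\|)^\gamma
 \quad\text{for some }\gamma\in(0,1).
\end{equation}
Admissible sequences form a vector space. For fixed $\xi$, the sequence
$\partial_\xi u_k$ is admissible, since it corresponds to
$|\xi_k|\le Cr_k^{1-\kappa}$. By Lemma~\ref{lem:derivative}, there are
$\eps_k\to0$ such that, within $Q_{r_0/r_k}$,
\begin{equation}\label{eq:wk}
 \K_kw_k^\pm\le\eps_k,\qquad\text{and}\qquad
 |\K_kw_k|\le\eps_k\quad\text{in }\Omega_{u_k}.
\end{equation}

\subsection{A Liouville theorem in the transport variables}

\begin{proposition}\label{prop:limit}
Let $w_k$ be admissible. A subsequence converges almost everywhere, and in
$L^\infty_{\mathrm{loc}}(\Omega_U)$, to a function $w$ which vanishes on
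$\Lambda_U$ and is independent of $x$. It satisfies $\HH w=0$ in
$\Omega_U$ and $\HH|w|\le0$ everywhere. If $w\ge0$, then $w_k^-\to0$ in
$L^\infty_{\mathrm{loc}}(\R^{1+D+n})$.
\end{proposition}

\begin{proof}
The convergence follows from Lemma~\ref{lem:compact}(ii) and
Proposition~\ref{prop:blowup}(i), since $\partial\Lambda_U$ is a null set.
By \eqref{eq:wk}, $\K_0w=0$ in $\Omega_U$ and $\K_0|w|\le0$ everywhere.
The last assertion follows from Lemma~\ref{lem:compact}(i). It remains to
prove that $w$ is independent of $x$. Put $T=0$ if $U=t^-$, and $T=\infty$
otherwise.

\emph{Step 1: $w$ is continuous in $\{t<T\}$.} We only need to consider
$T=\infty$ and $z_1\in\partial\Lambda_U$. By
Proposition~\ref{prop:global}(iii) and convexity, there are $e$ and $\rho$
such that $\Lambda_U$ contains the ball of radius $\lambda\rho$ about
$(t_1,v_1+\lambda e)$ for all $\lambda\in(0,1)$. The field $Y_0$ has no
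$v$-component. By the scaling of $S$, it follows that
$\pi_{z_1,\eps}(\Lambda_U)\ge c>0$ for $\eps=\rho\lambda^{2s}/2$. Let
$\ell=\limsup_{z\to z_1}|w|$. Apply \eqref{eq:mean} to $|w|$, let
$z\to z_1$ using Lemma~\ref{lem:TV}, and then let $\lambda\to0$. We obtain
$\ell\le(1-c)\ell$, so $\ell=0$.

\emph{Step 2: small translations.} Suppose that $w$ is independent of
$x_{i+1},\dots,x_D$, which is no restriction when $i=D$. Put
$[g]=\sup|g|/(1+\|z\|)^\gamma$. For $\lambda>0$, let $\mathcal W_\lambda$
be the space of functions $g$ with $[g]<\infty$ which are independent of
$x_{i+1},\dots,x_D$, are continuous in $\{t<T\}$, vanish on
$\delta_\lambda\Lambda_U$, and satisfy $\K_0g=0$ in
$\delta_\lambda\Omega_U$. By Lemma~\ref{lem:comparison}(i), they satisfy
$\K_0|g|\le0$ in $\{t<T\}$. Since they vanish for $t\ge T$, this holds
everywhere. Let $\Delta_hg$ be the increment of $g$ with step $h$ in the
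variable $x_i$. By \eqref{eq:Y0}, $\Delta_h$ maps $\mathcal W_\lambda$
into itself. We claim that, for some $h_0>0$ independent of $\lambda$,
\begin{equation}\label{eq:half}
 [\Delta_hg]\le\tfrac12[g]\qquad
 \text{for }g\in\mathcal W_\lambda,\ |h|\le h_0.
\end{equation}

For $R\ge1$ we have $g\circ\delta_R\in\mathcal W_{\lambda/R}$ and
$[g\circ\delta_R]\le R^\gamma[g]$. Taking $R=1+\|z\|$, we see that it
suffices to prove $\sup_{Q_1}|\Delta_hg|\le\frac12[g]$. Let
$g_j\in\mathcal W_{\lambda_j}$, $[g_j]=1$, and $h_j\to0$. Along a
subsequence, the convex sets $\delta_{\lambda_j}\Lambda_U$ converge
locally to a closed convex set. Off its boundary, a further subsequence of
$g_j$ converges locally uniformly, by Lemma~\ref{lem:compact}(ii). Hence
$\Delta_{h_j}g_j\to0$ almost everywhere. By Lemma~\ref{lem:compact}(i),
the convergence is uniform in $Q_1$. This proves \eqref{eq:half}.

\emph{Step 3: conclusion.} The identity $2\Delta_h=\Delta_{2h}-\Delta_h^2$
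and \eqref{eq:half} give $[\Delta_hg]\le\frac23[\Delta_{2h}g]$ for
$|h|\le h_0$. Since $2/3<2^{-1/2}$, iteration gives
$[\Delta_hg]\le C|h|^{1/2}[g]$ for $|h|\le h_0$. Apply this to
$g=w\circ\delta_R$ with step $hR^{-\mathsf d_i}$. For fixed $z$ and $h$,
\[
 |\Delta_hw(z)|\le C|h|^{1/2}R^{\gamma-\mathsf d_i/2}\longrightarrow0
 \qquad\text{as }R\to\infty.
\]
Thus $w$ is independent of $x_i$, and we conclude by descending induction
on $i$.
\end{proof}

\subsection{Positivity}

For $b\in\R^n$, define
\[
 \gamma_b=s\quad\text{if }s>\tfrac12,\qquad
 \gamma_b=\tfrac12+\tfrac1\pi\arctan|b|\quad\text{if }s=\tfrac12.
\]

\begin{lemma}\label{lem:hopf}
Let $b$ satisfy \eqref{eq:monotone}, and let $a\in(\gamma_b,1)$. If the
limit in Proposition~\ref{prop:limit} satisfies $w\ge0$ and
$w\not\equiv0$, then $w>0$ in $\Omega_U$ and
$\sup_{Q_\theta}w\ge c\theta^a$ for $\theta\le1$. Moreover,
$\sup_{Q_\theta}U\ge c\theta^{1+a}$ for $\theta\le1$.
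\end{lemma}

\begin{proof}
Let $b'\in\R^n$, $a'\in(\gamma_{b'},1)$, and
$\phi(v)=((\rho^2-|v|^2)^+)^{a'}$. Put $\ell=\rho-|v|$. By rescaling,
dominated convergence, and \eqref{eq:power}, the quantity
$\ell^{2s-a'}(\LL\phi+|b'||\nabla\phi|)$ has a limit as $\ell\downarrow0$.
The limit is $(2\rho)^{a'}c_{a'}$ if $s>1/2$, and
$(2\rho)^{a'}a'(\cot\pi a'+|b'|)$ if $s=1/2$. It is negative in both
cases. Hence $\LL\phi+b'\cdot\nabla\phi\le C\phi$ in $B_\rho$, and
$e^{-Ct}\phi(v+b't-y)$ is a subsolution of $\HH$ in the tube
\[
 \mathcal T=\{t_2<t<t_1,\ |v+b't-y|<\rho\}.
\]
Suppose that $\mathcal T\subset\Omega_U$ and that $w>0$ on the closed
bottom face of $\mathcal T$. Then Lemma~\ref{lem:comparison}(ii) gives
\begin{equation}\label{eq:tube}
 w\ge c\,\phi(v+b't-y)\qquad\text{in }\mathcal T.
\end{equation}

Let $(t_1,v_1)\in\Omega_U$. By \eqref{eq:monotone}, $\Omega_U$ contains a
convex set $E=\{t<t_1,\ |v-v_1+b(t-t_1)|<\rho_1\}$. If $w$ vanished in
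$E$, the equation would give $\int w(z+h)K(h)\d h=0$ there, so that $w=0$
for $t<t_1$. Since $\HH w\le0$, this would imply $w\equiv0$. Hence $w>0$
at some point of $E$. Applying \eqref{eq:tube} in a thin tube about the
segment from that point to $(t_1,v_1)$, we get $w(t_1,v_1)>0$.

Since $0\in\partial\Lambda_U$, there is $(\eta_t,\eta_v)\ne0$ with
$\eta_tt+\eta_v\cdot v\le0$ on $\Lambda_U$. As $(1,-b)\in\Lambda_U$, we
have $\eta_t\le\eta_v\cdot b$. It follows that
\[
 \{t<0,\ e\cdot(v+bt)>0\}\subset\Omega_U,
\]
where $e=\eta_v/|\eta_v|$, or $e$ is any unit vector if $\eta_v=0$. Put
$b'=b+\eps e$, with $\eps>0$ so small that $a>\gamma_{b'}$. The tube
$\{-1<t<0,\ |v+b't-e|<1\}$ and its closed bottom face lie in this set. Now
\eqref{eq:tube}, with $a'=a$, $v=\theta e/2$, and $t\uparrow0$, gives the
lower bound for $w$.

If $U=t^-$, the bound for $U$ holds because $2s<1+a$. Otherwise, apply
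what we have proved to $w=\partial_\xi U$, with $\xi$ from
Proposition~\ref{prop:global}(ii). By \eqref{eq:horizontal} and convexity,
for small $\theta$,
\[
 c\theta^a\le\sup_{Q_\theta}|\nabla_vU|\le\theta^{-1}\sup_{Q_{2\theta}}U.
 \qedhere
\]
\end{proof}

\subsection{The barrier argument}

We now pass from positivity of the limit to an inequality which holds up
to the free boundary of $u_k$. The proof is a nonlocal version of the
barrier arguments in \cite{Caffarelli} and \cite[Lemma~5.1]{Nystrom}.

\begin{proposition}\label{prop:barrier}
Let $w_k$ and $w_k'$ be admissible. Suppose that $w_k\to w$ as in
Proposition~\ref{prop:limit}, with $w\ge0$ and $w\not\equiv0$. Then there
are $\theta,\delta>0$ such that, for large $k$,
\[
 w_k\ge\delta|w_k'|\qquad\text{in }Q_\theta.
\]
\end{proposition}

\begin{proof}
Let $\chi,\theta,c$ be as in \eqref{eq:strict}. Fix $\gamma'<1$ larger
than the exponents in \eqref{eq:admissible} for both sequences. Choose a
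smooth sublinear $\Psi\ge0$ with $\Psi=0$ in $Q_\theta$ and
$\Psi\ge(1+|z|)^{\gamma'}$ outside $Q_{2\theta}$. Then choose $\eps>0$
with $\eps|\K_k\Psi|\le c/2$ in $Q_{2\theta}$.

By Lemma~\ref{lem:hopf}, there is $A$ such that $Aw\ge\chi U$ on the
compact set $\{\chi U\ge\eps/2\}\subset\Omega_U$. On this set $w_k\to w$
uniformly. Elsewhere $\chi u_k\le\eps/2+o(1)$, and $w_k^-\to0$ locally
uniformly. Hence $\chi u_k-Aw_k\le\eps/2+o(1)$ on every bounded set. Put
$g_k=Aw_k\pm\delta'w_k'$. By \eqref{eq:admissible}, if $\delta'$ is small
and $k$ is large, then
\begin{equation}\label{eq:global-lower}
 \chi u_k-g_k\le\tfrac34\eps(1+|z|)^{\gamma'}\qquad\text{in }\R^{1+D+n}.
\end{equation}

Fix such a $k$. The function $g_k$ is a directional derivative of $u_k$.
Let $g^\tau$ be the corresponding forward difference quotient, which is
continuous and is an average of translates of $g_k$. Consider
\[
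 W=\chi u_k-g^\tau-\eps\Psi.
\]
For small $\tau$, \eqref{eq:global-lower} gives $W\le0$ outside
$Q_{2\theta}$. On $\Lambda_{u_k}$ we have $W\le0$, because $g^\tau\ge0$
there. In $\Omega_{u_k}\cap Q_{2\theta}$, by \eqref{eq:strict} and
Lemma~\ref{lem:derivative},
\[
 \K_kW\le-c+C\eps_k+c/2\le0.
\]
Lemma~\ref{lem:comparison}(ii) gives $W\le0$. Letting $\tau\to0$, we
obtain $g_k\ge u_k\ge0$ in $Q_\theta$, for both signs.
\end{proof}

\section{Boundary oscillation of derivative quotients}
\label{sec:oscillation}

In this section $u$ denotes a centered solution. Fix $b\in\R^n$, $L\ge1$,
$\rho_0\in(0,1)$, and $\kappa\in(1+\gamma_b,2)$. We consider the cone
condition
\begin{equation}\label{eq:cone}
 |\nabla u|\le Lq\quad\text{in }Q_{\rho_0},\qquad
 q=-\partial_tu+b\cdot\nabla_vu.
\end{equation}
It will be verified near every non-degenerate point in
Section~\ref{sec:normal}.

\subsection{Doubling}

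Let $g$ be positive, bounded, non-decreasing, and right-continuous on
$(0,\infty)$. We call $r$ an \emph{$a$-dominant scale} for $g$ if
$g(r)\ge r^a$ and $g(Rr)\le R^ag(r)$ for all $R\ge1$. Maximizing
$g(r)/r^a$ over half-lines gives the first two facts below. The third holds
because $[\eta r,r]$ contains a dominant scale.
\begin{enumerate}[label=\textnormal{(D\arabic*)}]
\item If $g(\rho)\ge A\rho^a$ with $A\ge1$, there is a dominant scale in
$[\rho,(\sup g/A)^{1/a}]$.
\item If $r$ is dominant and $g(\theta r)>(2\theta)^ag(r)$ with
$\theta<1/2$, there is a dominant scale in $[\theta r,r/2]$.
\item Suppose that $r_1\le\eta$ is dominant, and that each dominant
$r\le\eta$ is followed by another in $[\eta r,r/2]$. Then
$g(r)\ge(\eta r)^a$ and $g(Rr)\le\eta^{-a}R^ag(r)$ for all $r\le r_1$ and
$R\ge1$.
\end{enumerate}

\begin{lemma}\label{lem:doubling}
There is $\eta>0$ with the following property. If $u$ satisfies
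\eqref{eq:cone} and $r\le\eta$ is $\kappa$-dominant for $m$, then
$[\eta r,r/2]$ contains another $\kappa$-dominant scale. If $s>1/2$, this
holds for all centered solutions, without \eqref{eq:cone}.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $u^k,r_k$ with $\eta=1/k$. They form a
blow-up sequence. If $s=1/2$, its limit $U$ satisfies \eqref{eq:monotone}
with the given $b$. If $s>1/2$, it satisfies \eqref{eq:monotone} with
$b=0$. By Lemma~\ref{lem:hopf} with $a<\kappa-1$, we have
$\sup_{Q_\theta}U>(2\theta)^\kappa$ for some $\theta<1/2$. For large $k$,
(D2) gives a contradiction.
\end{proof}

\subsection{The quotient contraction}

\begin{proposition}\label{prop:osc}
Fix $r_1\in(0,\eta)$. Let $\mathcal F$ be the family of centered solutions
which satisfy \eqref{eq:cone} and have a $\kappa$-dominant scale for $m$
in $[r_1,\eta]$. There are $\alpha\in(0,1)$ and $C$ such that
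\[
 \osc_{Q_r\cap\{q>0\}}\frac{\nabla u}{q}\le Cr^\alpha
 \qquad\text{for }u\in\mathcal F,\ r\le\rho_0.
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:doubling} and (D3), any choice of $u^k\in\mathcal F$ and
$r_k\to0$ gives a blow-up sequence. We pass to subsequences without
comment.

\emph{Step 1: doubling for the gradient.} Let $M(r)$ be the
right-continuous version of $\sup_{Q_r}|\nabla u|$, and fix
$\gamma\in(\kappa-1,1)$. We claim that, uniformly in $\mathcal F$ and for
small $r$,
\begin{equation}\label{eq:M}
 M(r)\ge cr^\gamma,\qquad M(Rr)\le CR^\gamma M(r)\quad\text{for }R\ge1.
\end{equation}
We have $M(r)\ge cm(r)/r\ge cr^{\kappa-1}$. By (D1) and (D3), it is
therefore enough to find $\eta'>0$ such that each $\gamma$-dominant scale
$r\le\eta'$ for $M$ is followed by another in $[\eta'r,r/2]$.

Let $u^k,r_k$ be counterexamples with $\eta'=1/k$, and put
\begin{equation}\label{eq:qk}
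 q_k=\frac{q^k\circ\delta_{r_k}}{M_k(r_k)}.
\end{equation}
This sequence is admissible, since $\gamma<2s$. Its limit $q_\infty$ is
nonnegative. If $q_\infty\equiv0$, then Proposition~\ref{prop:limit},
applied to $\pm q_k$, shows that $q_k\to0$ uniformly in $Q_2$. This is
impossible, as $\sup_{Q_2}q_k\ge1/L$ by \eqref{eq:cone}. Hence
Lemma~\ref{lem:hopf} gives
\[
 \liminf_{k\to\infty}\frac{M_k(\theta r_k)}{M_k(r_k)}
 \ge c\theta^{\kappa-1}>(2\theta)^\gamma
\]
for small $\theta$. This contradicts (D2) and proves \eqref{eq:M}.

\emph{Step 2: decay of the oscillation.} Let $w$ be a partial derivative
of $u$, and let $\omega(r)$ be the oscillation of $w/q$ in
$Q_r\cap\{q>0\}$. Then $\omega\le2L$, and $w=0$ where $q=0$ in
$Q_{\rho_0}$. For $\vartheta\in(0,\rho_0/2)$, define $\alpha$ by
$\vartheta^{-\alpha}=1+\vartheta$. It suffices to find $\vartheta$ such
that
\begin{equation}\label{eq:induction}
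 \omega(\vartheta^j)\le8L\vartheta^{j\alpha}\qquad\text{for all }j\ge1,
\end{equation}
for every $u\in\mathcal F$ and every $w$. The inequality is trivial for
$j=1,2$.

Suppose that it fails for a sequence $\vartheta_k\to0$, with data
$u^k,w^k$, and that the first failure occurs at $j_k+1$. Then
$\alpha_k\to0$ and $r_k=\vartheta_k^{j_k}\to0$. Let $\lambda_k$ be the
infimum of $w^k/q^k$ in $Q_{r_k}\cap\{q^k>0\}$. Define $q_k$ by
\eqref{eq:qk}, and put
\[
 w_k=\frac{(w^k-\lambda_kq^k)\circ\delta_{r_k}}
 {8Lr_k^{\alpha_k}M_k(r_k)}.
\]
By \eqref{eq:induction} for $j\le j_k$,
\begin{equation}\label{eq:osc-k}
 \osc_{Q_R\cap\{q_k>0\}}\frac{w_k}{q_k}\le(1+\vartheta_k)R^{\alpha_k},
 \qquad 1\le R\le\rho_0/r_k.
\end{equation}
With \eqref{eq:M}, this gives $|w_k|\le CR^{\gamma+\alpha_k}$ in $Q_R$ for
these $R$. The same bound holds for larger $R$, because
$|w_k|\le Cr_k^{-\gamma-\alpha_k}$. The direction defining $w_k$ has
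length at most $Cr_k^{-\gamma-\alpha_k}$. Thus $w_k$ and $q_k$ are
admissible.

As in Step 1, $q_\infty\not\equiv0$, so $q_\infty>0$ in $\Omega_U$. By
\eqref{eq:osc-k}, there is $\lambda\in\R$ such that
\[
 \lambda q_\infty\le w_\infty\le(\lambda+1)q_\infty.
\]
At least one of these inequalities is not an identity. Suppose that it is
the first, the other case being symmetric. By
Proposition~\ref{prop:barrier}, $w_k-\lambda q_k\ge\delta q_k$ in a fixed
cylinder $Q_\theta$, for some $\delta\in(0,1)$ and all large $k$. The same
proposition gives $(\lambda+1+\delta/2)q_k-w_k\ge0$ there, after
decreasing $\theta$. Hence the oscillation of $w_k/q_k$ in $Q_\theta$ is
at most $1-\delta/2$. For large $k$ we have $\vartheta_k<\theta$ and
$1-\delta/2<\vartheta_k^{\alpha_k}$. Then \eqref{eq:induction} holds for
$j_k+1$, a contradiction.
\end{proof}

\section{H\"older continuity of the normal and proof of the main theorem}
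\label{sec:normal}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p_0$ be non-degenerate. Apply Lemma~\ref{lem:lifting} at $p_0$, and
let $\tilde u_p$ be the centered solution at $p\in\Gamma_u\cap G_0$.

\emph{Step 1: a cone of monotonicity.} By \eqref{eq:m}, there is
$\kappa\in(2s,2)$ such that $m(r)/r^\kappa$ is unbounded as $r\to0$ for
$\tilde u_{p_0}$. By (D1), there are dominant scales $r_k\to0$, and they
give a blow-up sequence $u_k\to U$. Let $\xi$ be as in
Proposition~\ref{prop:global}(ii). Apply Proposition~\ref{prop:barrier}
with $w_k=\partial_\xi u_k$, taking for $w_k'$ each partial derivative of
$u_k$. For some $k$ we get $|\nabla u_k|\le C\partial_\xi u_k$ near the
origin. The inequality persists, with a larger constant, if we decrease
$\xi_t$ slightly. We may thus assume that $\xi_t<0$. Undoing the dilation
and normalizing $\xi$, we obtain \eqref{eq:cone} for $\tilde u_{p_0}$,
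with some $b$, $L$, and $\rho_0$.

Since $\Pi_p$ is a submersion, $|\nabla\tilde u_p|$ is comparable to
$|\nabla u|\circ\Pi_p$. By Lemma~\ref{lem:lifting}(i),
\[
 -\partial_t\tilde u_p+b\cdot\nabla_v\tilde u_p
 =\bigl(b-Y(p_0)+o(1)\bigr)\cdot(\nabla u\circ\Pi_p)
 \qquad\text{as }(p,z)\to(p_0,0).
\]
Consequently $|\nabla u|\le C(b-Y(p_0))\cdot\nabla u$ near $p_0$. After
changing $L$ and $\rho_0$, condition \eqref{eq:cone} holds for all
$\tilde u_p$ with $p$ near $p_0$.

\emph{Step 2: nearby points are non-degenerate.} Increase $\kappa$ so that
$1+\gamma_b<\kappa<2$, and let $\eta$ be given by
Lemma~\ref{lem:doubling}. Given $A$, we can choose $r_1$ with
$m(r_1)>Ar_1^\kappa$ for $\tilde u_{p_0}$. By continuity the same holds
for $\tilde u_p$ when $p$ is near $p_0$. If $A$ is large, (D1) shows that
all these functions belong to the family $\mathcal F$ of
Proposition~\ref{prop:osc}. By (D3),
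\begin{equation}\label{eq:nondeg}
 \sup_{Q_r}\tilde u_p\ge cr^\kappa\qquad\text{for }r\le r_1,
\end{equation}
uniformly in $p$. In particular, these points are non-degenerate.

\emph{Step 3: the normal.} By Proposition~\ref{prop:osc}, the direction of
$\nabla\tilde u_p$ oscillates by at most $Cr^\alpha$ in $Q_r$. In this
cylinder $D\Pi_p=D\Pi_p(0)+O(r)$, and the transpose of $D\Pi_p(0)$ is
uniformly injective. Note also that $u$ is not constant in any ball
centered on $\Gamma_u$. By \eqref{eq:balls}, there is therefore a unit
vector $\nu(p)$ such that, for small $\rho$,
\begin{equation}\label{eq:direction}
 \bigl|\nabla u-|\nabla u|\,\nu(p)\bigr|\le C\rho^\beta|\nabla u|
 \quad\text{in }B_\rho(p),\qquad \beta=\alpha/\mathsf d_*.
\end{equation}
Comparing this estimate at two points gives
$|\nu(p)-\nu(p')|\le C|p-p'|^\beta$.

By \eqref{eq:direction}, $u$ is non-decreasing in $B_\rho(p)$ along every
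unit vector $e$ with $e\cdot\nu(p)\ge C\rho^\beta$. We have $u(p)=0$, and
$p$ is a limit of points of $\Omega_u$. Hence, in $B_{\rho/2}(p)$, we have
$u>0$ where $(z-p)\cdot\nu(p)>C\rho^{1+\beta}$, and $u=0$ where
$(z-p)\cdot\nu(p)<-C\rho^{1+\beta}$. Thus, near $p_0$, $\Omega_u$ is the
region above a Lipschitz graph in the direction $\nu(p_0)$. The graph has
a tangent plane with normal $\nu(p)$ at each of its points, so it is
$C^{1,\beta}$.
\end{proof}

\section{Growth at the free boundary and failure of smooth fit}
\label{sec:growth}

\subsection{Non-characteristic points}

\begin{proof}[Proof of Theorem~\ref{thm:growth}\textnormal{(i)}]
Let $O$ be a small ball about $p$, and put $q=\nu(p)\cdot\nabla u$. By
\eqref{eq:direction}, $|\nabla u|\le2q$ in $2O$. Let $\varrho$ be a
regularized signed distance to $\Gamma_u$ in $2O$ \cite{Lieberman},
extended to a $C^{1,\beta}$ function on the whole space with
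$|\varrho|\le1/2$. In $2O\cap\Omega_u$ it is comparable to
$\dist(\cdot,\Gamma_u)$ and satisfies $|D^2\varrho|\le C\varrho^{\beta-1}$.
Moreover, $\nabla\varrho(p)$ is a positive multiple of $\nu(p)$.

We first record a rough lower bound. Let $z=p'+\ell\nu(p)$, with
$p'\in\Gamma_u$ and $\ell>0$. Monotonicity, \eqref{eq:balls}, and
\eqref{eq:nondeg} give $u(z)\ge\sup_{B_{c\ell}(p')}u\ge c\ell^\kappa$.
Semiconvexity gives $u(z)\le\ell q(z)+N\ell^2$. Hence
\begin{equation}\label{eq:rough}
 q\ge c\varrho^{\kappa-1}\qquad\text{in }O\cap\Omega_u.
\end{equation}

We use powers of $\varrho$ as barriers, as in \cite{RSdomains}. Let
$a\in(0,1)$, and decrease $\beta$ so that $a(1+\beta)<2s$. For
$z\in\frac32O\cap\Omega_u$, compare $\varrho^+(z+h)^a$ with
$((\varrho(z)+\nabla_v\varrho(z)\cdot h)^+)^a$. The difference is at most
$C|h|^{a(1+\beta)}$ for all $h$, and at most
$C\varrho(z)^{a+\beta-2}|h|^2$ for $|h|\le c\varrho(z)$. Thus
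\eqref{eq:power} gives
\[
 \K(\varrho^+)^a=c_a|\nabla_v\varrho|^{2s}\varrho^{a-2s}
 +a\varrho^{a-1}Y\varrho+O\bigl(\varrho^{a(1+\beta)-2s}\bigr).
\]
For small $\eps>0$, define
\[
 \begin{aligned}
 \psi_\pm&=(\varrho^+)^s\mp(\varrho^+)^{s+\eps},&a_\pm&=s,
 &&\text{if }s>1/2,\\
 \psi_\pm&=(\varrho^+)^{a_\pm},&a_\pm&=\gamma(p)\mp\eps,
 &&\text{if }s=1/2.
 \end{aligned}
\]
In the first case we require $\eps<\min\{s\beta,2s-1\}$. In the second,
note that $\cot\pi\gamma(p)=-Y\varrho(p)/|\nabla_v\varrho(p)|$. After
shrinking $O$, in both cases $\psi_\pm$ is comparable to
$\varrho^{a_\pm}$ and
\[
 \pm\K\psi_\pm\ge c\varrho^{a_\pm-1}\qquad\text{in }2O\cap\Omega_u.
\]

Let $\Psi\ge0$ be smooth, equal to $0$ in $\frac14O$ and to a large
constant outside $\frac12O$. By Lemma~\ref{lem:derivative}, $\K q^+\le C$
in $O$. For large $C_1$ and small $\tau>0$,
Lemma~\ref{lem:comparison}(ii) applies to
$q^+-C_1\psi_+(\cdot+\tau\nu(p))-\Psi$ in
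$O\cap\{\varrho(\cdot+\tau\nu(p))>0\}$. Letting $\tau\to0$, we get
$q\le C\varrho^{a_+}$ in $\frac14O\cap\Omega_u$.

For the lower bound, fix $a\in(\max\{\kappa-1,a_-\},1)$, and let
$W=c_1\tau^{a-a_-}\psi_--q-\Psi$. If $c_1$ is small, \eqref{eq:rough}
gives $W\le0$ in $O\cap\{\varrho\ge\tau\}$. In $O\cap\{0<\varrho<2\tau\}$
we have $\K W\le-c\tau^{a-1}+C$, which is negative for a small fixed
$\tau$. Also $W\le0$ outside $\frac12O$, and $W\le C\psi_-$ in $O$.
Lemma~\ref{lem:comparison}(ii) gives $q\ge c\varrho^{a_-}$ in
$\frac14O\cap\Omega_u$. The assertions follow by integrating the two
bounds in the direction $\nu(p)$.
\end{proof}

\subsection{Characteristic points}

\begin{proof}[Proof of Theorem~\ref{thm:growth}\textnormal{(ii)}]
Let $\tilde u$ be the centered solution at $p$. By
Section~\ref{sec:normal}, every sequence $r_k\to0$ gives a blow-up
sequence for $\tilde u$.

\emph{Step 1: every limit equals $t^-$.} Otherwise some limit $U$
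satisfies \eqref{eq:horizontal}. Since $2s\ge1$, the functions
$U\circ\delta_\lambda$ satisfy the same inequality, on sets which exhaust
the space as $\lambda\to0$. After normalization, each of them is a limit
of rescalings of $\tilde u$. A diagonal argument gives a blow-up sequence
$u_k\to U'$ with $|\nabla U'|\le e\cdot\nabla_vU'$ everywhere.
Proposition~\ref{prop:barrier}, with $w_k=e\cdot\nabla_vu_k$, then gives
$|\nabla u|\le Ce\cdot\nabla_vu$ near $p$. By \eqref{eq:direction}, this
contradicts $\nu_v(p)=0$.

\emph{Step 2: decay of $\nabla_v\tilde u$.} Put
$A(r)=\sup_{Q_r}|\nabla_v\tilde u|$. By \eqref{eq:direction},
$A(r)\le Cr^\beta$. Fix $\gamma\in(\max\{\beta,2s-1\},1)$. We claim that
$A(r)\le Cr^\gamma$. If not, the finite numbers
$\sup_rA(r)/(r^\gamma+r^\beta/k)$ tend to infinity. Choose $r_k$ at which
the quotient is at least half of its supremum. Then $r_k\to0$,
$A(r_k)\ge r_k^\gamma$, and
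\[
 A(Rr_k)\le2\max\{R^\gamma,R^\beta\}A(r_k)\qquad\text{for all }R>0.
\]
The components of $(\nabla_v\tilde u)\circ\delta_{r_k}/A(r_k)$ are thus
admissible. By Step 1, Proposition~\ref{prop:limit}, and
\eqref{eq:liouville}, their limits are constant in $\{t<0\}$. Letting
$R\to0$ shows that the constants are zero. By
Proposition~\ref{prop:limit}, the convergence to zero is uniform in $Q_1$,
which contradicts the normalization.

\emph{Step 3: the size of the jump.} By Step 2,
$\tilde u(0,0,h)\le C|h|^{1+\gamma}$, and $1+\gamma>2s$. Hence $\LL u(p)$
converges absolutely. If $\chi=1$ near the origin, \eqref{eq:F} gives
\[
 F_k(0)=\frac{r_k^{2s}}{m(r_k)}\bigl(a+O(r_k^{1+\gamma-2s})\bigr).
\]
We saw in the proof of Proposition~\ref{prop:blowup} that $F_k(0)\to1$
when $U=t^-$. Therefore
\[
 r^{-2s}m(r)=(1+o(1))\bigl(a+O(r^{1+\gamma-2s})\bigr)
 \qquad\text{as }r\to0.
\]
By Step 1, $m(r/2)/m(r)\to2^{-2s}$, so $m(r)\ge c_\eps r^{2s+\eps}$ for
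every $\eps>0$. Hence $a>0$ and $r^{-2s}\tilde u\circ\delta_r\to at^-$.
The conclusion follows from Lemma~\ref{lem:lifting}(i).
\end{proof}

\subsection{Optimal regularity}

\begin{proof}[Proof of Theorem~\ref{thm:optimal}]
Semiconvexity bounds $\LL u$ from above, and $\LL u\ge f-Yu$. Thus $\LL u$
is locally bounded in $G$. Since $u$ is continuous, the bound holds on
every slice with $(t,x)$ fixed. For $s\ne1/2$,
\cite[Theorem~1.1]{RSstable} states that
\[
 \|w\|_{C^{2s}(B_{1/2})}\le
 C\bigl(\|w\|_{L^\infty(\R^n)}+\|(-\Delta)^sw\|_{L^\infty(B_1)}\bigr).
\]
This proves the first assertion. For the example, we use the fact that a
fixed obstacle appears to move in a frame traveling at high velocity.

\emph{Step 1: the obstacle.} Let $g\in C_c^\infty(\R^n)$, with $g\ge0$ and
$g\not\equiv0$, and put $V=e^{-t\LL}g$. Choose
$\zeta\in C_c^\infty(\R^{1+n})$ such that $\zeta=1$ on
$\{0\}\times\operatorname{supp}g$, $\zeta=t-|v|^2$ near $(1,0)$, and
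$\zeta<1$ in $((0,1]\times\R^n)\setminus\{(1,0)\}$. Let
$\psi\in C_c^\infty(\R^{1+n})$ equal $\zeta V$ for $t\ge0$. Write
$x=(x_1,x')$, let $\chi(x')$ be a cutoff equal to $1$ near $0$ (with
$\chi=1$ if $n=1$), and define
\[
 \varphi_\lambda(x,v)=\psi(x_1/\lambda,v-\lambda e_1)\,\chi(x'/\lambda),
 \qquad\lambda\ge1.
\]
The Galilean map $(t,x,v)\mapsto(t,x+\lambda te_1,v+\lambda e_1)$
preserves \eqref{eq:model}. It turns the obstacle into
$\psi(t+x_1/\lambda,v)\chi(x'/\lambda)$. We work in these coordinates, and
denote the solution of \eqref{eq:cauchy} by $u_\lambda$.

The right-hand sides $f_\lambda$ satisfy the assumptions of
Proposition~\ref{prop:cauchy} uniformly, and they converge locally
uniformly to $f_\infty=-\HH\psi$. Hence the $u_\lambda$ lie in one class
$\mathcal S$ and converge locally uniformly to the solution $u_\infty$
with datum $f_\infty$. By uniqueness, $u_\infty=(1-\zeta)V$ for $t\le1$.
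In particular, $u_\infty$ vanishes at $p_0=(1,0,0)$, and its left time
derivative there is $-V(1,0)<0$.

\emph{Step 2: a characteristic point.} There are points
$z_\lambda\in\Lambda_{u_\lambda}$ with $z_\lambda\to p_0$. Otherwise
$\K u_\infty=f_\infty$ near $p_0$, and $\partial_tu_\infty$ would be
continuous there by Lemma~\ref{lem:compact}(ii). This is incompatible with
$u_\infty\ge0$.

Let $x_\lambda$ be the $x$-coordinate of $z_\lambda$. Let $t_\lambda$ be
the first time $t\ge1/2$ at which $u_\lambda(t,x_\lambda,\cdot)$ has a
zero in $\overline B_1$, and let $E_\lambda$ be the set of these zeros. By
the choice of $\zeta$, $t_\lambda\to1$ and $E_\lambda$ shrinks to $\{0\}$.
Take $v_\lambda\in\partial E_\lambda$, and put
$p_\lambda=(t_\lambda,x_\lambda,v_\lambda)\in\Gamma_{u_\lambda}$.

Fix $\kappa\in(1+s,2)$. For each small $r$, the centered solution at
$p_\lambda$ satisfies $m(r)\ge cr^{2s}$ when $\lambda$ is large, with $c$
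independent of $r$. By (D1), Lemma~\ref{lem:doubling}, and (D3), the point
$p=p_\lambda$ is non-degenerate for large $\lambda$. Fix such a $\lambda$.
If $\nu_v(p)\ne0$, the direction $(-\eps,0,-\nu_v(p))$ points into the
contact set for small $\eps>0$. This contradicts the choice of
$t_\lambda$. Hence $\nu_v(p)=0$, and Theorem~\ref{thm:growth}(ii) gives
\begin{equation}\label{eq:jump}
 \LL u_\lambda(p)>f_\lambda(p).
\end{equation}

\emph{Step 3: loss of regularity.} If $\nu_v$ vanished near $p$, the $C^1$
hypersurface $\Gamma_{u_\lambda}$ would be locally invariant under
translations in $v$. This is impossible, since
$v_\lambda\in\partial E_\lambda$. Thus there are non-degenerate points
$p_j\to p$ with $\nu_v(p_j)\ne0$. Suppose that $u_\lambda$ is uniformly
$C^{2s+\eps}$ in $v$ near $p$. Then $\LL u_\lambda$ is continuous there,
by dominated convergence. In $\Omega_{u_\lambda}$ we have
$\LL u_\lambda-f_\lambda=-Yu_\lambda$, and this tends to zero at each
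$p_j$, by Theorem~\ref{thm:growth}(i). It follows that
$\LL u_\lambda(p)=f_\lambda(p)$, contrary to \eqref{eq:jump}.
\end{proof}

\section{Further remarks}\label{sec:remarks}

Step 1 in the proof of Theorem~\ref{thm:main}, together with
\eqref{eq:direction}, gives $\nu\cdot Y<b\cdot\nu_v$. Hence
$\nu\cdot Y<0$ at every non-degenerate characteristic point. Grazing
points, at which both the jumps and the transport are tangential, are
therefore always degenerate.

The exponent $\beta$ comes from a compactness argument. It is not explicit
and may depend on the point. We do not expect the free boundary to be
smooth in general. Even for $\partial_t+(-\Delta)^s$, distant singular
points limit its regularity in time \cite{SW}. The optimal regularity in
the present setting, and the structure of the degenerate set, remain open.

Two restrictions belong to the method. The assumption $s\ge1/2$ ensures
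that the vector $b$ in the cone condition does not grow under blow-up. For
$s<1/2$ transport dominates, and already the parabolic problem behaves
differently \cite{RT}. Rotation invariance of the kernel is used for
subordination in Lemma~\ref{lem:TV}. It is used more seriously in
Lemma~\ref{lem:mu}, through the identity
$\LL^2=-(-\Delta_v)^{2s-1}\Delta_v$. General stable kernels would require
a different proof of that lemma.

\end{document}
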